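\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Area of Julia sets of Cremer polynomials of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Qiao and Qu found a non-renormalizable cubic polynomial with a Cremer fixed point and a Julia set of positive area. We prove that every polynomial with a Cremer cycle has a Julia set of positive area, provided that the continued fraction of the rotation number does not contain too many entries of tower size. Nothing is assumed about the degree, the period or the critical orbits. For example, it suffices that the $n$th entry be bounded by a tower of $o(\log n)$ exponentials. The proof rests on a priori bounds, valid for all Cremer polynomials, which we deduce from an inequality for hyperbolic area.
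\end{abstract}
\maketitle

\section{Introduction and main results}

The question whether a polynomial Julia set can have positive area goes back to Fatou \cite{Fa}. The area is zero for many maps, among them the quadratic polynomials whose fixed Siegel disk has bounded type \cite{Mc} or a typical rotation number \cite{PZ}. Buff and Ch\'eritat \cite{BC}, completing a program of Douady, gave the first examples of positive area. These are quadratic, and some of them have a Cremer fixed point. Infinitely renormalizable examples with bounded combinatorics were then found by Avila and Lyubich \cite{AL} and by Dudko and Lyubich \cite{DL1}.

All these examples can be carried to higher degree by quadratic-like restrictions. Qiao and Qu \cite{QQ1} obtained an example which does not arise in this way. Put $f_\theta(z)=e^{2\pi i\theta}z(z+1)^2$.

\begin{theorema}[Qiao and Qu]
The cubic polynomial $f_\theta$ is non-renormalizable for every real $\theta$. For some $\theta$, the origin is a Cremer point of $f_\theta$ and the Julia set $J(f_\theta)$ has positive area.
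\end{theorema}

Their $\theta$ is produced by successive perturbations and is not explicit. Write $\theta=[0,a_1,a_2,\dots]$, and let $p_n/q_n$ be the convergents. In degree two, the same authors recently obtained an explicit condition \cite{QQ2}, using the pseudo-Siegel disks of Dudko and Lyubich \cite{DL2}.

\begin{theoremb}[Qiao and Qu]
Given $M$ and $l$, the following holds for all large $p$. Let $\theta$ be a non-Brjuno number such that any two large indices $i<j$ with $a_i,a_j>M$ satisfy $j-i<l$ or $j-i\geq p$. Then $e^{2\pi i\theta}z+z^2$ has a Julia set of positive area.
\end{theoremb}

They conjecture that every quadratic Cremer Julia set has positive area. The problem makes sense in every degree.

\begin{problem}
Which polynomials with a Cremer cycle have a Julia set of positive area?
\end{problem}

We show that a mild condition on the rotation number is enough. Let $T_0=1$ and $T_{k+1}=e^{T_k}$, and let $\log^*a$ be the largest $k$ with $T_k\leq a$. For $m<n$ put
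\[
h(m,n)=\max\{h\geq0:\ \text{at least $h$ of the entries } a_{m+1},\dots,a_n \text{ are }\geq T_h\}.
\]
We call $\theta$ \emph{$\varepsilon$-admissible} if there are integers $n_1<n_2<\cdots$ such that
\begin{equation}\label{adm}
1+h(n_k,n_{k+2})\leq\varepsilon\log(n_{k+1}-n_k)\qquad\text{for all }k.
\end{equation}
This depends only on the tail of the continued fraction. Our main result is as follows.

\begin{theorem}\label{main}
For every $d\geq2$ there is $\varepsilon_d>0$ with the following property. If a polynomial of degree $d$ has a Cremer fixed point whose rotation number is $\varepsilon_d$-admissible, then its Julia set has positive area.
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $h(n,4n)=o(\log n)$, as happens when $\log^*a_n=o(\log n)$. Then every polynomial, of any degree, with a Cremer cycle of multiplier $e^{2\pi i\theta}$ has a Julia set of positive area. In particular, this holds for the non-renormalizable cubic $f_\theta$ whenever $0$ is a Cremer point.
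\end{corollary}

\begin{remark}
By \cite{DLZ} and \cite{BCR}, an irrationally indifferent cycle of a polynomial is a Cremer cycle exactly when $\theta$ is not a Brjuno number. Our proofs do not use this. The non-Brjuno numbers covered by Corollary \ref{cor} form a dense uncountable set. One of them is given by $a_1=1$, $a_{n+1}=2^{q_n}$ if $n$ is a power of $2$, and $a_{n+1}=n$ otherwise. Here $n$ could be replaced by any tower of exponentials of $n$ of fixed height.
\end{remark}

\begin{remark}
Under the hypothesis of Theorem B, with $p>2l$, blocks of length $p$ give $h(n_k,n_{k+2})\leq\max(3l,\log^*M)$. So Theorem \ref{main} contains Theorem B and extends it to all polynomials.
\end{remark}

\begin{remark}
We do not prove that every Cremer Julia set has positive area. Condition \eqref{adm} fails when the continued fraction has very long runs of entries of tower size, and this happens on a residual set of $\theta$. Those rotation numbers remain open.
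\end{remark}

The main obstacle is the lack of a priori bounds. The Inou--Shishikura theory \cite{IS} used in \cite{BC,QQ1} concerns one critical point and rotation numbers of high type. Pseudo-Siegel bounds are available for quadratic polynomials \cite{DL2}, and for polynomials with all critical points on the Siegel boundary and their limits \cite{DLZ}. We use none of these results. Instead we work in the domains bounded by equipotentials, where the polynomial becomes a Blaschke product of bounded degree.

Let $f$ have degree $d$ and a Cremer fixed point at $0$. Let $G_f=\lim d^{-k}\log^+|f^k|$, and fix a large number $R_f$. For real $t\geq0$, let $X_t$ be the component of $\{G_f<R_fd^{-t}\}$ containing $0$. Let $\Phi_t:X_t\to\mathbb D$ be the Riemann map with $\Phi_t(0)=0$ and $\Phi_t'(0)>0$. Put $g_t=-\frac1{2\pi}\log|\Phi_t|$ on $X_t$, and $g_t=0$ elsewhere. The bound we need holds for every rotation number.

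\begin{theorem}\label{bounds}
There are $K\in\mathbb N$ and $y>0$, depending only on $d$, with the following property. Put $Y_n=q_ng_{Kq_n}$. Then
\[
H=\{z:\limsup_{n\to\infty}Y_n(z)>0\}
\]
is a full continuum containing $0$ and a critical point, and $f(H)\subset H$. Moreover, $Y_n\geq4y$ on $H$ for all large $n$.
\end{theorem}

The disks $\{Y_n\geq y\}$ play the role of the pseudo-Siegel disks of \cite{DL2}, and $H$ that of the mother hedgehog. Given these disks, the strategy is the one of Buff and Ch\'eritat \cite{BC}, which builds on McMullen \cite{Mc}. An orbit moving away from $H$ passes many places where nearby orbits are sent back towards $H$. The comparison of returning and escaping probabilities follows the idea of \cite{AL}, and the induction from deep to shallow levels appears in \cite{QQ2}. Lemma \ref{onestep} is a form of Yoccoz's estimate \cite{Yo}. The exponential gain in Lemma \ref{amplify} is familiar from near-parabolic renormalization \cite{Ch}. Lemma \ref{pullback} is a complex analogue of the negative Schwarzian derivative of high iterates \cite{Ko}.

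\section{Equipotential domains and near-rotations}

From now on $f$ has degree $d$ and a Cremer fixed point at $0$ with multiplier $e^{2\pi i\theta}$. The letters $C$ and $c$ denote positive constants which depend only on $d$ and may change from line to line. All \emph{levels} (indices of the $q_n$) are assumed to exceed a number $n_0$ which may depend on $f$. We write $z_k=f^k(z)$, and $\|x\|$ for the distance from $x\in\mathbb R$ to $\mathbb Z$. Recall that $q_{n+2}\geq2q_n$ and
\[
\frac1{2q_{n+1}}<\|q_n\theta\|<\frac1{q_{n+1}},\qquad \|k\theta\|\geq\|q_n\theta\|\quad(0<k<q_{n+1}).
\]

The domains $X_t$ are simply connected and strictly decreasing. They vary continuously in the sense of Carath\'eodory, so $g_t(z)$ is continuous in $t$. The map $f:X_{t+1}\to X_t$ is proper of degree at most $d$. Let $\rho_t$ be the hyperbolic metric of curvature $-1$ on $X_t$, with distance $\dist_t$, balls $B_t(z,R)$ and area $\area_t$. We take $R_f$ so large that $\area_0(X_1)\leq1$. Since $0$ is a Cremer point, $\Phi_t'(0)\to\infty$. By Koebe's theorem, $g_t\to0$ uniformly outside every neighborhood of $0$.

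Let $G_t$ be the Green function of $X_t$, normalized by $G_t(\cdot,0)=g_t$. For $t\geq1$ put $b_t=\sum_\nu G_t(\cdot,\nu)$, where $\nu$ runs over the nonzero zeros of $f$ in $X_t$, with multiplicity. Then
\begin{equation}\label{green}
g_{t-1}\circ f=g_t+b_t\quad\text{on }X_t,\qquad
\delta_t:=b_{t+1}(0)=\frac1{2\pi}\log\frac{\Phi_{t+1}'(0)}{\Phi_t'(0)}>0 .
\end{equation}
Both $b_t$ and $\delta_t$ are non-increasing in $t$, and $\delta_t\to0$.

We write $\|\varphi'\|$ for the norm of a derivative in hyperbolic metrics. We shall use the Schwarz--Pick lemma for derivatives \cite{Be}: \emph{if $\varphi:\mathbb D\to\mathbb D$ is holomorphic and not an automorphism, then $\operatorname{artanh}\|\varphi'\|$ is $1$-Lipschitz for the hyperbolic metric.}

\begin{lemma}\label{blaschke}
The map $f:X_{t+1}\to X_t$ has the following properties.
\begin{enumerate}
\item If $\delta_t\leq1$, it has a critical point $\xi$ with $g_{t+1}(\xi)\geq c\sqrt{\delta_t}$.
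\item The positive measure $\mu_{t+1}=\rho_{t+1}^2-f^*\rho_t^2$ has mass at most $2\pi(d-1)$.
\item For every $R$ there is $R'\geq R$ such that $f$ is injective on $B_{t+1}(z,R)$ whenever $B_{t+1}(z,R')$ contains no critical point. Every ball of radius $1$ contains a ball of radius $c$ on which $f$ is injective and $\|f'\|\geq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Blaschke product $\mathcal B=\Phi_t\circ f\circ\Phi_{t+1}^{-1}$ has a zero $a\neq0$ with $1-|a|\geq c\delta_t$. On the unit circle, $|\mathcal B'(\zeta)|\geq1+(1-|a|^2)/|\zeta-a|^2$. This exceeds $1+c$ on an arc of length $\sqrt{1-|a|}$. Since $0<|\mathcal B'(0)|<1$, Jensen's formula gives $\sum_\xi g_{t+1}(\xi)\geq c\sqrt{\delta_t}$. This proves (1).

The function $-\log\|\mathcal B'\|$ vanishes to second order on the circle. Its Laplacian is $\mu_{t+1}$ minus a mass $2\pi$ at each critical point. This gives (2).

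For (3), normalize the center of the ball and its image to be $0$. Every limit of Blaschke products of degree at most $d$ fixing $0$ is again such a product, hence nonconstant. If it has no critical point, it is a rotation. Both assertions follow by compactness.
\end{proof}

Put $W_t=\frac1{2\pi i}\log\Phi_t$, so that $\im W_t=g_t$. We have $\rho_t\leq|dW_t|/g_t$, and the ratio tends to $1$ as $g_t\to0$. Given $q=q_n$, we use the coordinate $w=qW_t$ with values in $\mathbb H/q\mathbb Z$, and we freely lift to the upper half-plane $\mathbb H$. We call $\im w$ the \emph{height}. Horizontal distances are taken modulo $q$. If $\dist_t(z,z')\leq L$, then the horizontal distance between $z$ and $z'$ is at most $C(L)$ times the larger height.

The next lemma is proved in Appendix A.

\begin{lemma}\label{rotation}
There is an absolute constant $C_0$ with the following property. Let $q=q_n$, let $\delta_t\leq q^{-2}$, and put $w=qW_t$ and $Y=\im w$. On $\{Y\geq C_0/8\}$ the map $f$ is injective and has a lift $F$ for which the following hold, with absolute constants.
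\begin{enumerate}
\item For $k\leq3q$ we have $|\im(F^k(w)-w)|\leq C$ and $|(F^k)'-1|\leq C/Y$.
\item There is a holomorphic function $\chi$ with $\chi(w+q)=\chi(w)+q$ and
\[
|\chi'-1|\leq C/Y,\qquad|\im(\chi(w)-w)|\leq C,\qquad|\chi\circ F-\chi-q\theta|\leq C/(qY).
\]
\item The $q$-periodic function $u=F^q-\id-qp_n$ tends to $\alpha=q(q\theta-p_n)$ at $i\infty$. It satisfies $|u|\leq2$, $|u|\leq2|\alpha|+Ce^{-cY}$, and $\frac12|u|\leq|u\circ F^k|\leq2|u|$ for $k\leq q$.
\end{enumerate}
Moreover, given $y'>0$ and $M$, if $q^2\delta_t$ is small enough, then for all $k\leq Mq$ the map $f^k$ sends $\{Y>y'\}$ injectively into $X_t$.
\end{lemma}

We fix $C_0$ very large compared with the constants in (1)--(3). The numbers $kq\theta$, $0\leq k<q$, lie within $1$ of distinct integers modulo $q$. So (1) and (2) give two facts about the orbit of a point $z$ of height $Y\geq C_0/4$.
\begin{itemize}
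\item[(R1)] The points $z_0,\dots,z_{q-1}$ have heights within $C$ of $Y$. They are $C$-dense in the horizontal line through $z$, and at most $C$ of them lie in any vertical strip of width $1$.
\item[(R2)] For $0<k\leq qY^{3/2}$, the point $z_k$ has height in $[Y/2,2Y]$. Its distance from $z$ in $\mathbb H/q\mathbb Z$ differs from $q\|k\theta\|$ by at most $q\|k\theta\|/100+Ck/(qY)$.
\end{itemize}

\section{Hyperbolic area and the scale of the critical points}

By Lemma \ref{blaschke}(2), each iterate destroys a bounded amount of hyperbolic area. The following consequence is the source of our a priori bounds.

\begin{lemma}\label{arealemma}
Let $t\geq1$ be an integer and let $U$ be an open set.
\begin{enumerate}
\item If $U\subset X_{t+1}$ and $f^t$ is injective on $U$, then $\area_t(U)\leq Ct$.
\item If $U\subset X_{2t+1}$ and the map $(i,z)\mapsto f^i(z)$ is at most $D$-to-one on $\{0,\dots,2t\}\times U$, then $\area_t(U)\leq CD$.
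\end{enumerate}
\end{lemma}

\begin{proof}
For every integer $s\geq1$,
\[
\rho_s^2=(f^s)^*\rho_0^2+\sum_{i=0}^{s-1}(f^i)^*\mu_{s-i}.
\]
Integrating over $U$ with $s=t$ gives (1), since $f^t(U)\subset X_1$. For (2), integrate over $U$ and sum over $s=t,\dots,2t$. Each $\mu_a$, $a\leq2t$, is pulled back by distinct iterates, so it contributes at most $2\pi(d-1)D$. Since $\rho_s\geq\rho_t$, we get $(t+1)\area_t(U)\leq(t+1)D+4\pi t(d-1)D$.
\end{proof}

\begin{proposition}\label{scale}
There is an integer $K\geq4$, depending only on $d$, such that
\[
cq_n^{-2}\leq\delta_t\leq q_n^{-2}\qquad\text{for }(K-3)q_n\leq t\leq Kq_n .
\]
\end{proposition}

\begin{proof}
Put $q=q_n$, and let $t$ be the least integer with $\delta_t\leq q^{-2}$. Then $t\to\infty$ as $n\to\infty$. By Lemmas \ref{blaschke}(1) and \ref{rotation}, there is a critical point $\xi$ with $c\leq qg_t(\xi)\leq C_0$. Take a large constant $Y$ and put $N=\lfloor qY^{3/2}\rfloor$. We claim that $t\leq2N$.

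Suppose not. The curve $\gamma=\{qg_t=Y\}$ has $\rho_t$-length at most $q/Y$. Let $k<N$. By (R2), $f^k(\gamma)$ winds around $0$ at heights in $[Y/2,2Y]$. So it passes within $\log Y+C$ of $\xi$ for $\dist_t$, and hence for $\dist_{t-k}$. It surrounds $0$, and $\dist_{t-k}(0,\xi)$ is very large because $t-k\geq t/2$. Therefore it contains an arc of $\rho_{t-k}$-length $1$ within $\log Y+C$ of $\xi$. On this arc $\|f'\|\leq1-cY^{-2}$, by the Schwarz--Pick lemma for derivatives. Thus
\[
\operatorname{length}_{t-k-1}f^{k+1}(\gamma)\leq\operatorname{length}_{t-k}f^k(\gamma)-cY^{-2}.
\]
Summing over $k$ gives $cNY^{-2}\leq q/Y$, which is false for large $Y$. This proves the claim and the upper bound, with an integer $K\geq2Y^{3/2}+3$.

For the lower bound, take $t=Kq$ and a small $y'>0$. If $q^2\delta_t$ is small enough, the last part of Lemma \ref{rotation} shows that $U=\{qg_t>y'\}$ lies in $X_{t+1}$ and that $f^t$ is injective on $U$. But $\area_t(U)\geq cq/y'$. For small $y'$ this contradicts Lemma \ref{arealemma}(1).
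\end{proof}

We now fix the notation
\begin{gather*}
t_n=Kq_n,\qquad t_n^-=(K-2)q_n,\qquad w_n=q_nW_{t_n},\qquad Y_n=q_ng_{t_n},\\
D_n=\{Y_n\geq C_0\},\qquad\Gamma_n=\partial D_n.
\end{gather*}
Let $u_n$ be the function $u$ of Lemma \ref{rotation} for $t=t_n$. Every critical point has $Y_n<C_0$. By Lemma \ref{blaschke}(1), there is a critical point $\xi_n$ with $Y_n(\xi_n)\geq c$.

The connected set $\{q_ng_{t_n^-}>C_0/2\}$ is mapped into $X_{t_n^-}$ by $f^{2q_n}$, so it lies in $X_{t_n}$. The maximum principle gives
\begin{equation}\label{window}
Y_n\leq q_ng_t\leq Y_n+C_0/2\qquad(t_n^-\leq t\leq t_n).
\end{equation}
For such $t$, the Schwarz lemma then gives $\rho_t\asymp\rho_{t_n}$ and $q_n|dW_t|\asymp|dw_n|$ on $\{Y_n\geq3C_0/4\}$.

\begin{lemma}\label{nonlinear}
If $\gamma\subset\{C_0\leq Y_n\leq2C_0\}$ is a continuum of $w_n$-diameter at least $1$, then $\max_\gamma|u_n|\geq c$.
\end{lemma}

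\begin{proof}
We may assume that $\gamma$ has diameter $1$. Let $\zeta\in\Gamma_n$ lie vertically above $\xi_n$. By (R1), some $\gamma'=f^k(\gamma)$ with $k<q_n$ lies within $C$ of $\zeta$. It has diameter at least $1/2$, and $\max_{\gamma'}|u_n|\leq2\max_\gamma|u_n|$.

Consider two maps from $X_{t_n}$ to $X_{t_n^-}$, namely $f^{q_n}$ and the inclusion. Identify both domains with $\mathbb D$, sending $\zeta$ to $0$. The inclusion is univalent, with derivative at least $c$ in modulus at $0$. The map $f^{q_n}$ has a critical point in a fixed compact subset of $\mathbb D$. The two maps differ by at most $C|u_n|$ on $\gamma'$, a continuum of definite size in a fixed compact set. If the lemma failed, a limit of such pairs would consist of two equal maps, one univalent and one with a critical point.
\end{proof}

\begin{lemma}\label{onelevel}
There is a constant $C_1\geq C_0$ such that $\{Y_{n+1}\geq C_1\}\subset D_n$.
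\end{lemma}

\begin{proof}
By (R2), $f^{q_n}$ moves each point of $\Sigma=\{Y_{n+1}\geq C_1\}$ by at most $2$ in the coordinate $w_{n+1}$. So it moves it by at most $3/C_1$ for $\dist_{t_{n+1}}$, and hence for $\dist_{t_n}$. Thus $|u_n|\leq C/C_1$ on $\Sigma\cap\{C_0\leq Y_n\leq2C_0\}$. The set $\Sigma$ is a closed disk containing $0$. If it were not contained in $D_n$, it would contain a continuum crossing this annulus. For large $C_1$ that contradicts Lemma \ref{nonlinear}.
\end{proof}

\section{The proof of Theorem \ref{bounds}}

For $v\leq j$, the inclusion $X_{t_j}\subset X_{t_v}$ lifts to a univalent map $I_{v,j}:\mathbb H\to\mathbb H$ sending $w_j$ to $w_v$. Put
\[
\varphi_{v,j}=\Bigl|\frac{dw_v}{dw_j}\Bigr|,\qquad
\eta_{v,j}=\varphi_{v,j}\frac{Y_j}{Y_v},\qquad
m(v,j)=\max_{\Gamma_j}(\varphi_{v,j}+\eta_{v,j}).
\]
Thus $\eta_{v,j}\leq1$ is the hyperbolic derivative of $I_{v,j}$, and $\eta_{v,j}=\eta_{v,i}\eta_{i,j}$. By Koebe's theorem, $\varphi_{v,j}$ and $\eta_{v,j}$ vary by bounded factors on bounded hyperbolic balls of $\mathbb H$. Our aim is to show that $m(v,j)$ is summable in $j$.

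\begin{lemma}\label{flat}
On $\Gamma_j$ we have $\varphi_{v,j}\leq C(\eta_{v,j}^{1/3}+q_v/q_j)$ for $v<j$. In particular, $m(v,j)\leq C$.
\end{lemma}

\begin{proof}
Let $z\in\Gamma_j$, and write $\varphi$, $\eta$, $Y$ for the values of $\varphi_{v,j}$, $\eta_{v,j}$, $Y_v$ at $z$. Since $\varphi=\eta Y/C_0$, we may assume that $Y\geq\max(C_0,\eta^{-2/3})$.

By (R2) at level $j$, the points $z_k$ with $0<k<q_j$ are at $w_j$-distance at least $1/4$ from $z$. By the Koebe one-quarter theorem, they are at $w_v$-distance at least $\varphi/16$ from $z$. Put $Q=\min(Y^{1/2},(q_j-1)/q_v)\geq1$. Dirichlet's theorem gives $0<k\leq Qq_v$ with $q_v\|k\theta\|\leq1/Q$. By (R2) at level $v$, the $w_v$-distance from $z_k$ to $z$ is at most $C/Q$. Hence $\varphi\leq C(Y^{-1/2}+q_v/q_j)$, and $Y^{-1/2}\leq\eta^{1/3}$.
\end{proof}

\begin{lemma}\label{chain}
Let $v\leq j$ and $z\in D_j\setminus\{0\}$. There is a path $\gamma$ from $z$ to $D_v$ such that, for all $0\leq k\leq q_v$, the lengths of $f^k(\gamma)$ for $|dw_v|$ and for $|dw_v|/Y_v$ are at most
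\[
\Lambda(v,j)=C\sum_{v<i\leq j}m(v,i).
\]
\end{lemma}

\begin{proof}
We treat $i=j,j-1,\dots,v+1$ in turn, starting from $z$. At stage $i$ the current point lies in $D_i$. If its height $Y_i$ is less than $C_1$, move it vertically in the coordinate $w_i$ up to height $C_1$. By Lemma \ref{onelevel}, the point now lies in $D_{i-1}$. By Lemma \ref{rotation}(1), the image of this segment under $f^k$ has bounded $w_i$-length and lies at heights in $[C_0/2,2C_1]$. So both of its lengths at level $v$ are at most $Cm(v,i)$.
\end{proof}

\begin{proposition}\label{decay}
We have $m(v,j)\leq Ce^{-c\sqrt{j-v}}$.
\end{proposition}

\begin{proof}
Let $z\in\Gamma_j$, let $l$ be large, and put $b=\lfloor\sqrt l\rfloor$. By Lemma \ref{flat}, it suffices to show that $\eta_{j-l,j}(z)<e^{-\kappa b}$ for a small constant $\kappa<1/5$. Suppose not. The interval $[j-l/2,j]$ contains at least $b/3$ consecutive intervals of length $b$. For one of them, say $[v,v+b]$, we have
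\[
\eta_{v,v+b}(z)\geq e^{-3\kappa}.
\]
Put $v'=v+b-2$. We shall show that $Y_i(z)\geq2^{b/3}$ for $i=v$ or $i=v'$. Then $\varphi_{i,j}(z)\geq e^{-\kappa b}2^{b/3}/C_0$, which contradicts Lemma \ref{flat} for large $l$.

Let $R$ be a large constant. If $g_{t_v}(z)\geq e^{-2R}$, then $Y_v(z)\geq e^{-2R}q_v\geq2^{b/3}$, because $v\geq l/2$. So assume that $g_{t_v}(z)<e^{-2R}$. The hyperbolic ball of radius $R$ about $w_{v+b}(z)$ in $\mathbb H$ then projects injectively onto a set $U\subset B_{t_{v+b}}(z,R)$. We choose $\kappa$ so small, in terms of $R$, that the Schwarz--Pick lemma for derivatives gives $\eta_{v,v+b}\geq1/2$ on $U$. Hence
\begin{equation}\label{bigarea}
\area_{t_v}(U)\geq ce^R,
\end{equation}
with $c$ independent of $R$.

For $0\leq i\leq2t_v$ we have $t_{v+b}-i>t_{v'}$, so $f^i(U)\subset B_{t_{v'}}(z_i,R)$. Take $R'$ from Lemma \ref{blaschke}(3). Suppose that the balls $B_{t_{v'}}(z_i,R')$, $0\leq i\leq2t_v$, are pairwise disjoint. Then at most $d-1$ of them contain a critical point, and Lemma \ref{arealemma}(2) applies with $D=d^{d-1}$. We choose $R$ so large that this contradicts \eqref{bigarea}. It follows that
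\begin{equation}\label{close}
\dist_{t_{v'}}(z_i,z_{i'})\leq2R'\qquad\text{for some }0\leq i<i'\leq2t_v .
\end{equation}

We have $i'\leq2Kq_v\leq q_{v'}$, and $q_{v'}\|(i'-i)\theta\|\geq c2^{b/2}$. Apply Lemma \ref{chain} at level $v'$, where $\Lambda(v',j)\leq Cl$ by Lemma \ref{flat}. Then apply (R1) and (R2) to the endpoint of the path in $D_{v'}$. We find that, in the coordinate $w_{v'}$, the points $z_i$ and $z_{i'}$ have horizontal distance at least $c2^{b/2}-Cl$ and heights at most $Y_{v'}(z)+Cl$. With \eqref{close} this gives
\[
Y_{v'}(z)\geq c2^{b/2}-Cl\geq2^{b/3}.\qedhere
\]
\end{proof}

Thus $\Lambda(v,j)$ is bounded. By Lemma \ref{chain}, there is a constant $0<y\leq1$ such that
\begin{equation}\label{confine}
D_j\subset\{Y_v\geq8y\}\qquad(j\geq v).
\end{equation}
We put
\[
Z_j=\{Y_j\geq y\},\qquad Z_j^-=\{q_jg_{t_j^-}\geq y\}.
\]
These are closed Jordan disks. By \eqref{green}, $f^k(Z_j)\subset Z_j^-$ for $0\leq k\leq2q_j$.

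\begin{lemma}\label{nest}
If $x\in\Gamma_j$ and $j\geq v+2$, then $B_{t_j^-}(x,L)$ has $\dist_{t_v}$-diameter at most $C(L)m(v,j)$. Consequently, for every $y'>0$,
\[
\{q_jg_{t_j^-}\geq y'\}\subset\{Y_v\geq4y\}
\]
as soon as $j-v$ is large in terms of $y'$ and $d$.
\end{lemma}

\begin{proof}
At $x$ we have $\rho_{t_v}/\rho_{t_j^-}\leq C\eta_{v,j}(x)$. By Koebe's theorem this ratio varies by a factor $C(L)$ on the ball. This proves the first assertion. By \eqref{window}, a point with $q_jg_{t_j^-}\geq y'$ lies in $D_j$ or within $\dist_{t_j^-}$-distance $C(y')$ of $\Gamma_j$. Now use \eqref{confine} and Proposition \ref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}]
Let $z\in H$. For some $y'>0$ and infinitely many $j$, both $z$ and $f(z)$ lie in $\{q_jg_{t_j^-}\geq y'\}$. By Lemma \ref{nest}, both points satisfy $Y_v\geq4y$ for all $v\geq n_0$. So $f(H)\subset H$, and $Y_v\geq4y$ on $H$. The same lemma gives a constant $\ell$ such that
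\begin{equation}\label{nested}
Z_j\subset Z_j^-\subset\{Y_v\geq4y\}\subset Z_v\qquad(j\geq v+\ell).
\end{equation}
Hence $H=\bigcap_kZ_{v+k\ell}$ is a nested intersection of closed disks, and so a full continuum. It contains $0$, and it contains any critical point which occurs infinitely often among the $\xi_n$.
\end{proof}

Since $H$ is connected and contains $0$ and a critical point, it meets every curve $\{Y_n=Y\}$ with $Y\geq C_0$. By (R1) and invariance,
\begin{equation}\label{dense}
\text{every point of $D_n\setminus\{0\}$ is within $w_n$-distance $C$ of $H$.}
\end{equation}

\section{Density of deep levels}

A \emph{$(v,Y)$-square} is a square of side $Y$ in the $w_v$-plane which has horizontal and vertical sides and lies in $\{\im w_v\geq Y\}$. The density of a set $S\subset\mathbb C$ in such a square means the density of its lift, for Lebesgue measure in the $w_v$-plane. Put $A_v=q_{v+1}/q_v$, so that $q_v\|q_v\theta\|<1/A_v$.

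\begin{lemma}\label{onestep}
We have $Y_v-C(1+\log A_v)\leq Y_{v+1}/A_v\leq Y_v$.
\end{lemma}

\begin{proof}
The upper bound says that $g_{t_{v+1}}\leq g_{t_v}$. Let $Y=C(1+\log A_v)$ with $C$ large. By Lemma \ref{rotation}(3), $|u_v|\leq3/A_v$ at heights above $Y/2$. So during $t_{v+1}=KA_vq_v$ iterations, the height of a point of $\{Y_v>Y\}$ changes by a bounded amount. Hence this connected set lies in $X_{t_{v+1}}$. Now apply the maximum principle to $g_{t_v}-g_{t_{v+1}}$.
\end{proof}

This estimate says nothing at heights below $\log A_v$. There a definite proportion of the points gains height exponentially.

\begin{lemma}\label{amplify}
There is a constant $L_0$ with the following property. If $Y\geq C$, every square of side $L_0$ in $\{\im w_v\geq Y\}$ contains the image under $I_{v,v+1}$ of a $(v+1,Y')$-square on which $|I_{v,v+1}'|\asymp1/Y'$, where
\[
Y'\geq c\min(A_v,e^{cY}).
\]
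\end{lemma}

\begin{proof}
Write $u=u_v$ and $I=I_{v,v+1}$, and let $M(s)$ be the maximum of $|u|$ at height $s$. The function $\log M$ is convex and non-increasing. We have $M(C_0)\leq2$, and $M(2C_0)\geq c$ by Lemma \ref{nonlinear}. So the slope of $\log M$ is at least $-C$ beyond $2C_0$.

Let $w^*$ be the center of the square, and put $M_*=M(\im w^*)$. Then $|u|\leq C(L_0)M_*$ on the square. By (R1) and Lemma \ref{rotation}(3), $|u|\geq M_*/2$ at some point within $C$ of $w^*$. The same lemma gives $1/M_*\geq c\min(A_v,e^{cY})$.

The disk $\{Y_{v+1}\geq2C_1\}$ contains $0$ and a point at bounded hyperbolic distance from $\xi_{v+1}$. At that point $Y_v\leq C$. So the disk contains a continuum of $w_v$-diameter $1$ which meets the horizontal line through $w^*$. Applying a suitable $f^k$ with $k<q_v$, we obtain a continuum of diameter at least $1/2$, within $C$ of $w^*$, on which $Y_{v+1}\geq C_1$. Take $L_0$ much larger than these distances. By normality of the functions $u/M_*$, this continuum contains a point $I(w')$, with $\im w'\geq C_1$, at which $|u|\geq cM_*$. By Cauchy's estimate, $|u|\asymp M_*$ on a disk $\Delta$ of definite radius about $I(w')$.

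On $\{\im w_{v+1}\geq C_1\}$ the map $f^{q_v}$ lifts to $w\mapsto w+\beta(w)$ with $1/4\leq|\beta|\leq2$, by Lemma \ref{rotation}(2). On this half-plane
\[
u(I(w))=I(w+\beta(w))-I(w).
\]
Indeed, $I(w)$ lies over $D_v$ by Lemma \ref{onelevel}, and the two sides agree modulo $q_v$ and have the same limit at $i\infty$. By Koebe's theorem, $|I'|\asymp|u\circ I|$ on this half-plane.

Put $Y'=c'/M_*$ with $c'$ a small constant. A path in this half-plane which starts at $w'$ and has length at most $3Y'$ is mapped by $I$ into $\Delta$, since $|I'|\leq CM_*$ as long as the image stays in $\Delta$. So the square of side $Y'$ with lower left corner $w'+iY'$ has the required properties.
\end{proof}

\begin{proposition}\label{trap}
There are constants $Y_*$ and $0<c_*<1$ with the following property. Let $j<n$. If a measurable set $S$ has density at least $1/2$ in every $(n,Y)$-square with $Y\geq2^{(n-j)/2}$, then it has density at least $c_*^{1+h(j,n)}$ in every $(j,Y_*)$-square.
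\end{proposition}

\begin{proof}
We define a sequence of pairs, starting from $(j,Y_*)$ with $Y_*$ large. Given a pair $(v,Y)$ with $v\leq n$ and $Y\geq Y_*$, let $i$ be the first level in $[v,n)$ such that
\[
\log A_i\geq\bigl(Yq_i/(2q_v)\bigr)^{1/2}.
\]
If there is none, let $i=n$. Put $Y^\sharp=Yq_i/(2q_v)$. Summing Lemma \ref{onestep} over the levels $v\leq i'<i$ gives
\[
0\leq Y_v-\frac{q_v}{q_i}Y_i\leq C\sum_{i'\geq v}\Bigl(\frac{Yq_v}{q_{i'}}\Bigr)^{1/2}\leq C\sqrt Y .
\]
So on $\{Y_v\geq Y\}$ the function $(q_v/q_i)w_i$ has derivative $1+O(Y^{-1/2})$ with respect to $w_v$. Hence every $(v,Y)$-square contains the image of an $(i,Y^\sharp)$-square, which fills a definite proportion of it with bounded distortion.

If $i=n$, we stop. Otherwise we call $i$ a \emph{large step}, and we pass to the pair $(i+1,Y^+)$, where $Y^+=\exp((Y^\sharp)^{1/3})$. To compare densities, pack the $(i,Y^\sharp)$-square with squares of side $L_0$ and apply Lemma \ref{amplify} to each. The resulting squares have side at least $c\exp((Y^\sharp)^{1/2})\geq Y^+$, so we can pack them with $(i+1,Y^+)$-squares. Therefore, if $S$ has density at least $p$ in every $(i+1,Y^+)$-square, it has density at least $cp$ in every $(v,Y)$-square.

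We have $Y^\sharp\geq2^{(i-v-3)/2}Y$ and $Y^+\geq4Y^\sharp$. So the process ends with $(n,Y^\sharp)$-squares with $Y^\sharp\geq2^{(n-j)/2}$. If there are $N$ large steps, $S$ has density at least $c^{N+1}$ in every $(j,Y_*)$-square.

It remains to bound $N$. At a large step, both $(Y^+)^{1/4}$ and $a_{i+1}\geq A_i-1$ are at least $\exp(Y^{1/4})$. By induction, the $k$th large step has $a_{i+1}\geq T_k$. Hence $N\leq2h(j,n)$.
\end{proof}

\section{Return of escaping orbits}

Let $\Omega=\widehat{\mathbb C}\setminus H$. This is a conformal disk, with hyperbolic metric $\rho_\Omega$ and balls $B_\Omega(z,L)$. For $z$ close to $H$, Koebe's theorem shows that $B_\Omega(z,L)$ has Euclidean diameter at most $C(L)\dist(z,H)$.

We first show that an orbit which leaves $Z_v$ soon passes near a disk which is sent back into $D_v$.

\begin{lemma}\label{gate}
There is a constant $L_1$ with the following property. Let $q=q_v$ and $t_v-1\leq t\leq t_v$, and let $qg_t(x)=y$. Then there is $0\leq k<q$ with $x_k\notin H$, and there is a Euclidean disk $U\subset B_\Omega(x_k,L_1)$, such that:
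\begin{enumerate}
\item $U$ is disjoint from $Z_v$ and has radius at least $c\dist(x_k,H)$;
\item $U$ meets $f^{-1}(H)$;
\item if $S$ has density at least $p$ in every $(v,Y_*)$-square, then $\area(U\cap f^{-1}(S))\geq cp\area(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ lie above $x$ at height $2C_0$ in the coordinate $qW_t$. Then $\dist_{t-k}(x_k,\zeta_k)\leq C$. For $0\leq k<q$ put $\sigma_k=qb_{t-k}(\zeta_k)$, so that
\[
qb_{t_v}(\zeta_k)\leq\sigma_k\leq qb_{t_v^-}(\zeta_k).
\]
Let $t_v^-\leq\tau\leq t_v$. Every zero $\nu\neq0$ of $f$ in $X_\tau$ has $g_\tau(\nu)\leq\delta_{\tau-1}\leq q^{-2}$. The points $\zeta_k$ have height comparable to $1$ in the coordinate $qW_\tau$. Therefore
\begin{equation}\label{poisson}
qG_\tau(\zeta_k,\nu)\asymp\frac{q^2g_\tau(\nu)}{1+\Delta^2},
\end{equation}
where $\Delta$ is the horizontal distance from $\zeta_k$ to $\nu$ in that coordinate.

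Use \eqref{poisson} and (R1) with $\tau=t_v$. Since $\delta_{t_v-1}\geq cq^{-2}$, we get $\max_k\sigma_k\geq c$. Using them with $\tau=t_v^-$, we get $\sum_k\min(\sigma_k,\epsilon)\leq C\sqrt\epsilon$ for $0<\epsilon<1$. Fix a small constant $\epsilon$, and let $k$ be the first index with $\sigma_k>\epsilon$. Harnack's inequality gives $qb_{t-i}(x_i)\leq C\sigma_i$. So \eqref{green} yields
\[
y\leq qg_{t-k}(x_k)\leq y+C\sqrt\epsilon\leq2y .
\]

Put $\tau=t-k$ and work in the coordinate $qW_\tau$. Since $\sigma_k>\epsilon$, there is a zero $\nu$ with $q^2g_\tau(\nu)\geq c$ at bounded horizontal distance from $\zeta_k$, and hence from $x_k$. Let $x'$ lie above $\nu$ at a small height $y'<y/10$. By \eqref{green}, we have $qg_{\tau-1}\circ f\asymp1/y'$ on $B_\tau(x',1)$, with constants independent of $y'$.

By Lemma \ref{blaschke}(3), this ball contains a Euclidean disk $U$ of definite hyperbolic size, on which $f$ is univalent with bounded distortion, and whose image contains a hyperbolic ball of definite radius. These constants are also independent of $y'$. By \eqref{window}, $f(U)$ contains a disk of radius $c/y'$ in the $w_v$-plane, at heights comparable to $1/y'$. We fix $y'$ so small that this disk contains a $(v,Y_*)$-square and, by \eqref{dense}, a point of $H$. This gives (2) and (3).

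On $U$ we have $Y_v\leq qg_\tau<y$, so $U\cap Z_v=\emptyset$. Every point of $U$ is joined to $x_k$ by a path of bounded $\rho_\tau$-length at heights at most $2y$. Since $qg_\tau\geq4y$ on $H$, the path stays at a definite $\dist_\tau$-distance from $H$. Hence $\rho_\Omega\leq C\rho_\tau$ along it, and $U\subset B_\Omega(x_k,L_1)$. Finally, $\dist_\tau(x_k,H)\leq C$ by \eqref{dense}. With Koebe's theorem, this gives the bound on the radius.
\end{proof}

We want to pull $U$ back along long orbits. Critical orbits outside $H$ may accumulate on $H$, so this needs an argument.

\begin{lemma}\label{pullback}
Let $L>0$, and let $j$ be large in terms of $L$ and $f$. If $z_0,\dots,z_s\in Z_j\setminus H$, then for each $i\leq s$ the branch of $f^{-(s-i)}$ sending $z_s$ to $z_i$ extends to $B_\Omega(z_s,L)$, and maps it into $B_\Omega(z_i,2L)$.
\end{lemma}

\begin{proof}
In this proof derivatives are measured in $\rho_\Omega$. Let $G_\Omega$ be the Green function of $\Omega$ with pole at $\infty$, extended by $0$ on $H$. Let $\mathcal V$ be the finite set of critical values in $\Omega$. Comparing $\Omega\setminus\mathcal V$ with an annulus bounded by $H$ and a level curve of $G_\Omega$, we get $\log(\rho_{\Omega\setminus\mathcal V}/\rho_\Omega)\leq C_fG_\Omega^2$ near $H$. Here $C_f$ depends on $f$. Since $f$ is a covering over $\Omega\setminus\mathcal V$, for $z$ near $H$ with $f(z)\notin H$ we have
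\begin{equation}\label{gainloss}
\log\|f'(z)\|\geq\psi(z)-C_fG_\Omega(f(z))^2,\qquad
\psi=\log\frac{\rho_{f^{-1}(\Omega)}}{\rho_\Omega}\geq0 .
\end{equation}

Take a large level $v$ and put $q=q_v$. By \eqref{nested}, the disks $Z_v^-$ shrink to $H$. So $\epsilon_v=\max_{Z_v^-}G_\Omega$ tends to $0$, and we may assume that $Z_v^-\setminus H$ contains no critical point or critical value. We claim that
\begin{equation}\label{sumG}
\sum_{k=0}^qG_\Omega\circ f^k\leq C\qquad\text{on }Z_v .
\end{equation}
The sum is subharmonic, so it suffices to consider $x\in\partial Z_v$. Let $\zeta\in\Gamma_v$ lie above $x$. For a suitable constant $C$, the ball $B_{t_v^-}(\zeta_k,C)$ contains $x_k$, and by \eqref{dense} it contains a subcontinuum of $H$ of hyperbolic diameter $1$. On $B_k=B_{t_v^-}(\zeta_k,C+1)$, write $G_\Omega$ as a positive harmonic function minus the Green potential of its Riesz measure $\omega$. The two terms are equal on the subcontinuum. Integrating against its equilibrium measure and using Harnack's inequality, we get $G_\Omega(x_k)\leq C\omega(B_k)$. The balls $B_k$ have bounded overlap by (R1), and $\omega$ has bounded total mass. This proves \eqref{sumG}.

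Thus, along any orbit of length at most $q$ starting in $Z_v$, the negative terms in \eqref{gainloss} add up to at most $CC_f\epsilon_v$ in absolute value. Consider
\[
\lambda=\log\|(f^q)'\|\qquad\text{on }Z_v\setminus f^{-q}(H).
\]
If $x\in\partial Z_v$, Lemma \ref{gate}(2) gives $k<q$ with $\psi(x_k)\geq c$. So $\lambda>0$ on $\partial Z_v\setminus f^{-q}(H)$ when $v$ is large. By \eqref{gainloss}, $\liminf\lambda\geq0$ at points of $H$, and $\lambda\to+\infty$ at points of $f^{-q}(H)\setminus H$. Moreover,
\[
\Delta\lambda=(e^{2\lambda}-1)\rho_\Omega^2,
\]
so $\lambda$ has no negative interior minimum. Hence $\lambda\geq0$. Fix such a $v$, with $CC_f\epsilon_v\leq\log2$. Then
\begin{equation}\label{half}
\|(f^s)'(z)\|\geq1/2\qquad\text{whenever }z_0,\dots,z_s\in Z_v\setminus H .
\end{equation}

For large $j$ we have $B_\Omega(z,2L)\subset\operatorname{int}Z_v$ for all $z\in Z_j\setminus H$. We now use descending induction on $i$. The image of the branch at time $i+1$ is simply connected and contains no critical value, so the branch at time $i$ exists. Consider the image under this branch of a geodesic from $z_s$ of length less than $L$. As long as it remains in $Z_v$, its length is less than $2L$, by \eqref{half}. So it never leaves $B_\Omega(z_i,2L)$.
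\end{proof}

Fix an integer $N\geq0$, and let
\[
E_j=E_j(N)=\{z:\ z_k\notin Z_j\text{ for some }0\leq k\leq N\}.
\]
By \eqref{nested}, $E_v\subset E_j$ for $j\geq v+\ell$. No constant below depends on $N$. We now enlarge $\ell$, depending only on $d$, so that for large $v$,
\begin{equation}\label{collar}
B_\Omega(z,2L_1+2)\subset Z_{v-\ell}\qquad(z\in Z_v\setminus H).
\end{equation}
To see that this is possible, suppose that the ball is not contained in $Z_v$. Then it contains a point $x\in\partial Z_v$, and its Euclidean diameter is at most $C\dist(x,H)$. By \eqref{dense} and Lemma \ref{nest}, $\dist_{t_{v-\ell}}(x,H)$ is as small as we wish when $\ell$ is large. So the ball has small $\dist_{t_{v-\ell}}$-diameter. Since $Y_{v-\ell}(x)\geq4y$, this proves \eqref{collar}.

\begin{proposition}\label{return}
There is a constant $C_2$ with the following property. Let $j$ be large and let $n\geq j$. Suppose that the complement of $E_{j-2\ell}$ has density at least $p$ in every $(j,Y_*)$-square. Let $Q$ be a square in $\{\im w_n\geq C_2\}$, and let $Q'$ be the concentric square whose side is longer by $C_2$. Then
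\[
(1+cp)\,|Q\cap E_{j-2\ell}|\leq|Q'\cap E_j|,
\]
where $|\cdot|$ denotes area in the $w_n$-plane.
\end{proposition}

\begin{proof}
Let $z\in Q\cap E_{j-2\ell}$. Its orbit avoids $H$ until it leaves $Z_{j-2\ell}$, because $H$ is forward invariant. By \eqref{confine}, $z\in Z_j$. Let $s_0\geq1$ be the first time with $z_{s_0}\notin Z_j$. Then
\[
q_jg_{t_j}(z_{s_0})<y\leq q_jg_{t_j-1}(z_{s_0}).
\]
By continuity in $t$, Lemma \ref{gate} applies to $x=z_{s_0}$. It gives $k<q_j$ and a disk $U\subset B_\Omega(z_s,L_1)$, where $s=s_0+k$. The points $z_0,\dots,z_s$ lie in $Z_j^-\subset Z_{j-\ell}$. In particular, $s<N$.

Apply Lemma \ref{pullback} with $L=L_1+1$, and let $V$ be the pullback of $U$ to time $0$. Since $U\cap Z_j=\emptyset$, we have $V\subset E_j$. By \eqref{collar}, the sets $V,f(V),\dots,f^s(V)$ lie in $Z_{j-2\ell}$. So a point of $V$ whose image under $f^{s+1}$ is not in $E_{j-2\ell}$ is itself not in $E_{j-2\ell}$. By Lemma \ref{gate} and Koebe's theorem, $V$ lies in a disk about $z$ of some radius $r\leq C\dist(z,H)$, and
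\[
\area(V\setminus E_{j-2\ell})\geq cpr^2 .
\]

By \eqref{dense}, this disk has bounded $w_n$-diameter, and $w_n$ has bounded distortion on it, provided that $C_2$ is large. Hence every point of $Q\cap E_{j-2\ell}$ is the center of a disk in the $w_n$-plane which lies in $Q'$ and in which $E_j\setminus E_{j-2\ell}$ has density at least $cp$. Vitali's covering lemma gives
\[
cp\,|Q\cap E_{j-2\ell}|\leq|Q'\cap(E_j\setminus E_{j-2\ell})|.
\]
Adding $|Q\cap E_{j-2\ell}|\leq|Q'\cap E_{j-2\ell}|$ completes the proof.
\end{proof}

\section{The proof of Theorem \ref{main}}

Let $\theta$ satisfy \eqref{adm}, where $\varepsilon$ is small in terms of $d$. Put $l_k=n_{k+1}-n_k$, so that $l_k\geq e^{1/\varepsilon}$. After discarding finitely many $n_k$, all the preceding results apply at levels $\geq n_1$.

\medskip
\noindent\textbf{Claim.} For all $k$ and $N$, the set $E_{n_k}(N)$ has density at most $1/2$ in every $(n_{k+1},Y)$-square with $Y\geq l_k^2$.
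\medskip

We fix $N$ and use descending induction on $k$. If $q_{n_{k+1}}\geq N$, then by (R1) the points of such a square stay in $D_{n_{k+1}}\subset Z_{n_k}$ for $N$ steps. So the density is $0$.

Assume the claim for $k+1$, and let $n_k+2\ell\leq j\leq n_{k+1}$. We apply Proposition \ref{trap} with $n=n_{k+2}$ and with $S$ the complement of $E_{n_{k+1}}$. This is allowed because $2^{(n-j)/2}\geq2^{l_{k+1}/2}\geq l_{k+1}^2$. Since $E_{j-2\ell}\subset E_{n_{k+1}}$, the complement of $E_{j-2\ell}$ has density at least
\[
c_*^{1+h(n_k,n_{k+2})}\geq l_k^{-\varepsilon\log(1/c_*)}\geq l_k^{-1/2}
\]
in every $(j,Y_*)$-square.

Let $Q$ be an $(n_{k+1},Y)$-square with $Y\geq l_k^2$, and put $r=\lfloor l_k/(2\ell)\rfloor$. Apply Proposition \ref{return} successively for $j=n_k+2\ell,\ n_k+4\ell,\dots,\ n_k+2r\ell$, enlarging the square each time. The side grows by at most $C_2l_k\leq Y$ in total, and the heights remain at least $Y/2$. Therefore
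\[
|Q\cap E_{n_k}|\leq4\,(1+cl_k^{-1/2})^{-r}\,|Q|\leq\tfrac12|Q|,
\]
since $l_k\geq e^{1/\varepsilon}$ is large. This proves the claim.

Let $S_k$ be the set of points whose whole forward orbit stays in $Z_{n_k}$. Letting $N\to\infty$ in the claim, we see that $S_k$ has positive area for every $k$. It remains to show that $S_k\subset J(f)$ for large $k$.

First, $H$ contains no periodic point $x\neq0$. Suppose that $x\in H$ has period $s$. Let $\zeta$ lie above $x$ at height $\max(C_0,Y_n(x))$ in the coordinate $w_n$. Then $\dist_{t_n}(\zeta,x)\leq C$, so $\dist_{t_n^-}(\zeta_s,\zeta)\leq C$ for large $n$. In the coordinate $q_nW_{t_n^-}$, the points $\zeta$ and $\zeta_s$ have horizontal distance at least $q_n\|s\theta\|/2-C$, by (R1) and (R2). Their heights are $o(q_n)$, because $g_t(x)\to0$. This is a contradiction.

The polynomial $f$ has finitely many attracting, parabolic and Siegel periodic points, and $0$ is not one of them. Since the disks $Z_n$ shrink to $H$, for large $k$ none of these points lies in $Z_{n_k}$. Suppose that some $z\in S_k$ belongs to the Fatou set. By Sullivan's theorem and the classification of periodic Fatou components \cite{Mi}, its orbit accumulates at one of these periodic points, or on a whole Jordan curve around the center of a Siegel disk. In either case the closed Jordan disk $Z_{n_k}$ contains the periodic point, which is impossible. So $S_k\subset J(f)$, and $J(f)$ has positive area.\qed

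\begin{proof}[Proof of Corollary \ref{cor}]
Take $n_k=2^{k+k_0}$. Given $\varepsilon>0$, condition \eqref{adm} holds when $k_0$ is large. If $f$ has a Cremer cycle of period $s$, apply Theorem \ref{main} to $f^s$, which has the same Julia set as $f$.
\end{proof}

\section{Appendix A}

\begin{proof}[Proof of Lemma \ref{rotation}]
All constants here are absolute. Put $\delta=\delta_t$ and $s=q\sqrt\delta\leq1$. Consider the lifts
\[
\mathcal J=W_t\circ W_{t+1}^{-1},\qquad\mathcal B=W_t\circ f\circ W_{t+1}^{-1}.
\]
Both are holomorphic on $\{\im W>\delta\}$. The functions $\mathcal J-\id$ and $\mathcal B-\id-\theta$ are $1$-periodic, have non-negative imaginary part, and tend to $i\delta$ at $i\infty$. Let $P$ be the sum of their imaginary parts. By the Herglotz representation, at height $g\geq2\delta$ they have modulus at most $C\delta(1+1/g)$ and derivative at most $CP/g$. So for $g\geq C\sqrt\delta$ the inverse $\mathcal J^{-1}$ exists and moves points by at most $g/10$. The lift of $f$ is $\mathcal B\circ\mathcal J^{-1}$.

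Rescale by $q$, and let $F$ and $p$ be this lift and the positive harmonic function $qP$, in the coordinate $w$. For $Y\geq Cs$ we get
\begin{equation}\label{basic}
\begin{gathered}
|\im(F(w)-w)|\leq Cp,\qquad|F'-1|\leq Cp/Y,\\
p\leq Cs^2\Bigl(\frac1Y+\frac1q\Bigr),\qquad\int_0^qp(x+iY)\,dx=2s^2 .
\end{gathered}
\end{equation}
In particular $\operatorname{Re}F'>0$ at heights $Y\geq Cs$, so $f$ is injective there.

\emph{Step 1: lowering an orbit.} Let $0<\vartheta<1$. Let $w$ have height $Y$ with $\vartheta Y\geq Cs$, and suppose that
\[
\sigma=\sum_{k<N}p(F^k(w))\leq c(\vartheta)Y.
\]
Let $I$ be the vertical segment from $w$ down to height $\vartheta Y$. We claim that, for $k\leq N$, the arc $F^k(I)$ lies at heights at least $\vartheta Y/2$, and that $p\leq C(\vartheta)p(F^k(w))$ on it.

Indeed, by \eqref{basic} the height of $F^k(w)$ differs from $Y$ by at most $C\sigma$. If the claim holds before time $k$, then $|(F^k)'-1|\leq C(\vartheta)\sigma/Y\leq\vartheta/10$ on $I$. So $F^k(I)$ is nearly a translate of $I$. This gives the bound on the heights, and Harnack's inequality gives the bound on $p$.

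\emph{Step 2: summing $p$ along orbits.} Let $A$ be a large constant. Call $Y$ \emph{good} if every point of height at least $Y$ has $3q$ iterates, along which the sum of $p$ is at most $As^2$. By \eqref{basic}, every $Y\geq q$ is good. We show that if $Y$ is good and large compared with $A^2$, then $Y/2$ is good.

By Step 1, the sum is at most $CAs^2$ for points of height at least $Y/4$. Fix $Y_1\geq Y/2$ and put $\epsilon=CA/Y_1$. At heights at least $Y_1/2$, for $k\leq3q$,
\[
|\im(F^k(w)-w)|\leq CA,\qquad|(F^k)'-1|\leq\epsilon .
\]
Define
\[
\chi=\frac1q\sum_{k<q}(F^k-kq\theta).
\]
Then $|\chi'-1|\leq\epsilon$, $|\im(\chi(w)-w)|\leq CA$ and $|u'|\leq\epsilon$. Moreover,
\begin{equation}\label{cohom}
\chi\circ F-\chi-q\theta=(u-\alpha)/q .
\end{equation}

Let $M$ be the maximum of $|u-\alpha|$ on the line of height $Y_1$, and let $w$ lie on that line. Along the orbit of $w$ we have $|u-\alpha|\leq M+1$. So \eqref{cohom} gives
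\begin{equation}\label{orbit}
|\chi(F^k(w))-\chi(w)-kq\theta|\leq3(M+1)\qquad(k\leq3q).
\end{equation}
Hence the points $F^k(w)$, $k<q$, are $C(A+M)$-dense in the line modulo $q$. Since iterates commute,
\begin{equation}\label{commute}
u(F^k(w))=F^k(w+u(w))-F^k(w)=(1+O(\epsilon))\,u(w)\qquad(k\leq q).
\end{equation}
It follows that $u$ oscillates by at most $C\epsilon(A+M)$ on the line. Its mean on the line is $\alpha$. Thus $M\leq C\epsilon(A+M)$, and so $M\leq CA^2/Y_1\leq1$.

Suppose that $Y_1<q$. By \eqref{orbit}, at most $CY_1$ of the $3q$ iterates lie in any vertical strip of width $Y_1$, with $C$ independent of $A$. By Harnack's inequality, the sum of $p$ along the orbit is at most $C\int_0^qp(x+iY_1)\,dx\leq As^2$. So $Y/2$ is good.

We conclude that some absolute constant is good. The estimates just obtained then give (1) and (2), and all of (3) except the exponential bound.

\emph{Step 3: the exponential bound.} Let $m(Y)$ be the supremum of $|u|$ at heights at least $Y$, and let $L$ be a large constant. At heights at least $Y+L/2$ we have $|u'|\leq Cm(Y)/L$. Use \eqref{commute} and the $C$-density of orbits. On each line of height at least $Y+L$, the oscillation of $u$ is at most $Cm(Y)(1/L+1/Y)\leq m(Y)/2$. Hence $m(Y+L)\leq|\alpha|+m(Y)/2$. This gives $m(Y)\leq2|\alpha|+Ce^{-cY}$.

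\emph{Step 4: small $s$.} Let $y'$ and $M$ be given as in the last assertion, and let $s$ be small. For a point of height at least $C_0$, the sum of $p$ over $Mq$ iterates is at most $C(M+1)s^2$. By Step 1, orbits starting at heights above $y'$ stay at heights at least $y'/2$ during this time. Since $f$ is injective at those heights, the assertion follows.
\end{proof}

\end{document}
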